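\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sW}{\mathcal{W}}
\newcommand{\sX}{\mathcal{X}}
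\newcommand{\sZ}{\mathcal{Z}}

\begin{document}

\title[Global deformations without a K\"ahler assumption]{Global deformations of
certain Hermitian symmetric spaces without a K\"ahler assumption}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every global deformation of $(\bP^1)^n$, as a compact complex
manifold, is an iterated $\bP^1$-bundle and hence projective. We also show that a
global deformation of a spinor variety, of a Grassmannian $\Gr(k,2k)$ or of an
exceptional Hermitian symmetric space is isomorphic to that space unless it
contains a rational curve homologous to zero.
\end{abstract}

\maketitle

\section{Introduction}

Let $p\colon\sX\to\Delta$ be a proper holomorphic submersion over the unit disk,
with fibers $X_t$. If all $X_t$ with $t\ne0$ are isomorphic to one manifold $S$,
we say that $X_0$ is a \emph{global deformation} of $S$. We are interested in the
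case where $S$ is a Hermitian symmetric space of compact type. For irreducible $S$
the basic problem goes back to Kodaira and Spencer \cite{KS58}:

\begin{question}\label{qu:irr}
Is every global deformation of an irreducible Hermitian symmetric space $S$ of
compact type isomorphic to $S$?
\end{question}

Siu \cite{Siu89} proved this for projective spaces and Hwang \cite{Hwa95} for
quadrics. Hwang and Mok \cite{HM98} proved it for all $S$ under the assumption
that $X_0$ is K\"ahler. Without that assumption $X_0$ is only Moishezon. A
Moishezon manifold with $b_2=1$ can contain curves of negative degree (see
\cite[\S5.3]{Kol91}), so a limit of lines might consist of a curve of large degree
together with some negative curves.

For reducible $S$ the complex structure does jump: the global deformations of
$\bP^1\times\bP^1$ are the even Hirzebruch surfaces \cite{Bri65}. Nakamura
\cite{Nak98} studied the corresponding problem for $\bP^2$-bundles over $\bP^1$,
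and Li \cite{Li18} showed that product structures persist in families of Fano
manifolds. In general one can at best hope that a product becomes a tower of
bundles. The first case with an arbitrary number of factors is the following.

\begin{question}\label{qu:prod}
Is every global deformation of $(\bP^1)^n$ an iterated $\bP^1$-bundle? In
particular, is it projective?
\end{question}

We answer Question~\ref{qu:prod} affirmatively for every $n$, with no assumption
on $X_0$ (Theorem~\ref{thm:prod}). For Question~\ref{qu:irr} we obtain only a
partial answer. If $S$ is a spinor variety, a Grassmannian $\Gr(k,2k)$, or one of
the two exceptional spaces, then $X_0\cong S$ provided no rational curve in $X_0$
is homologous to zero (Theorem~\ref{thm:irr}). This hypothesis holds when $X_0$ is
K\"ahler, but it allows curves of negative degree and reducible cycles homologous
to zero.

Both results rest on replacing the degree of a rational curve by a positive
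definite quadratic function of its splitting type. On ruled surfaces this function
is controlled by the second Chern character, and it can take the place of an ample
class in Mori's bend-and-break \cite{Mor79}. On Fano manifolds, the relation
between $\ch_2$ and families of rational curves was developed by de Jong--Starr
\cite{dJS07} and Araujo--Castravet \cite{AC12}. The last step in the proof of
Theorem~\ref{thm:irr} is the argument of Hwang and Mok.

Section~\ref{sec:central} collects facts about $X_0$ and about limits of surfaces.
In section~\ref{sec:ruled} we introduce the quadratic function and find a free
curve of degree one on $X_0$. Products of lines are treated in
section~\ref{sec:prod} and the irreducible spaces in section~\ref{sec:irr}.

The \emph{type} of a map $f\colon\bP^1\to X$ is the vector
$a=(a_1\ge\dots\ge a_n)$ with $f^*T_X\cong\bigoplus\sO(a_i)$. A non-constant $f$
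is \emph{free} if $a_n\ge0$, and \emph{standard} if $a=(2,1,\dots,1,0,\dots,0)$.
We write $\bP(V)$ for the space of lines in $V$.

\section{The central fiber}\label{sec:central}

From now on $S$ is one of the spaces in the table below, where $\bS_k$ denotes the
spinor variety of $\mathrm{SO}(2k)$. We let $n=\dim S$, and we let $L$ be the
ample generator of $\Pic S$, or the class of $\sO(1,\dots,1)$ in the first row.
Then
\begin{equation}\label{eq:chern}
  c_1(T_S)=\iota L,\qquad 2\ch_2(T_S)=\lambda L^2 .
\end{equation}
For irreducible $S$ we denote by $Z\subset\bP^{n-1}$ the variety of tangent
directions of lines through a point of $S$, and by $W$ the same variety for $Z$
(see \cite[\S2]{HM98}).
\[
\begin{array}{l|c|c|c|c|c}
S & n & \iota & \lambda & Z & W\\ \hline
(\bP^1)^n & n & 2 & 0 & & \\
\Gr(k,2k),\ k\ge3 & k^2 & 2k & 2 & \bP^{k-1}\times\bP^{k-1} & \bP^{k-2}\sqcup\bP^{k-2}\\
\bS_k,\ k\ge5 & \binom k2 & 2k-2 & 4 & \Gr(2,k) & \bP^1\times\bP^{k-3}\\
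E_6/P_1 & 16 & 12 & 6 & \bS_5 & \Gr(2,5)\\
E_7/P_7 & 27 & 18 & 8 & E_6/P_1 & \bS_5
\end{array}
\]
In the first two rows $\lambda$ is computed directly. In the others $b_4(S)=1$,
and $\lambda$ is determined by the formula
$2c_1(Z)=(\lambda+\dim Z)\,c_1(\sO_Z(1))$ of \cite[Prop.~1.3]{AC12}. Since $p$ is
differentiably trivial, \eqref{eq:chern} holds on $X_0$ as well. Degrees of curves
are always taken with respect to $L$.

Let $\bK$ be the algebraically closed field of convergent Puiseux series in $t$.
An algebraic object over $\bK$ is a family which depends meromorphically on some
$t^{1/N}$. When using such objects we tacitly shrink $\Delta$ and make the base
change $t\mapsto t^N$, which does not affect $X_0$.

\begin{lem}\label{lem:bimero}
After such a base change there is a bimeromorphic map
$\sX\dashrightarrow S\times\Delta$ over $\Delta$ which is biholomorphic for
$t\ne0$. The manifold $X_0$ is Moishezon and has the same Hodge numbers as $S$.
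\end{lem}

\begin{proof}
A basis of the free sheaf $p_*K_{\sX/\Delta}^{-1}$ defines a meromorphic map
$\sX\dashrightarrow\bP^N\times\Delta$ which is the anticanonical embedding for
$t\ne0$. Its image is a $\bK$-point of the orbit of $S$ in the Hilbert scheme of
$\bP^N$, so it is projectively equivalent to $S$ over $\bK$. This proves the first
claim. It follows that some modification of $\sX$ is projective over $\Delta$,
hence $X_0$ is Moishezon. Its Hodge numbers therefore add up to its Betti numbers,
and we conclude by semicontinuity.
\end{proof}

In particular $\Pic X_0=H^2(X_0,\bZ)$, every integral class of degree two comes
from a line bundle on $\sX$, and $X_0$ has no holomorphic forms of positive
degree. We will also use that the irreducible components of the Douady space of a
Moishezon manifold are compact and Moishezon \cite{Fuj82}, so that families of
curves in $X_0$ can be compactified.

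Let $\sH\to\Delta$ be the space of holomorphic maps from $\bP^1$ to the fibers of
$p$. It is smooth over $\Delta$ at free maps, and every rational curve through a
very general point of $X_0$ is free (cf.\ \cite[II.3]{Kol96}). We say that a
morphism $\bP^1_\bK\to S_\bK$ \emph{has good reduction} $f\in\sH_0$ if, by means
of Lemma~\ref{lem:bimero}, it extends to a holomorphic map
$\bP^1\times\Delta\to\sX$ which equals $f$ at $t=0$. Every free $f$ arises in this
way. Free curves on $X_0$ exist: take a section of $p$ through a very general
point $x\in X_0$, a line over $\bK$ through this section, and a component of the
limit cycle which contains $x$.

The next lemma allows us to pass to the limit with a surface containing a given
curve.

\begin{lem}\label{lem:limit}
Let $e\in\{1,2\}$, let $\Pi\subset\bP^{e+1}_\bK$ be a smooth surface of degree
$e$, and let $g\colon\Pi\dashrightarrow S_\bK$ be generically finite. Let
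$j\colon\bP^1_\bK\to\Pi$ parametrize a hyperplane section along which $g$ is
regular. Assume that $g\circ j$ has good reduction $f$, with $f$ generically
injective, and let $U\subset\sH_0$ be a neighborhood of $f$. Then, for suitable
coordinates on $\bP^{e+1}_\bK$, the following holds.
\begin{enumerate}[(i)]
\item The limit $\Pi_0\subset\bP^{e+1}$ is reduced and irreducible, and the
induced map $g_0\colon\Pi_0\dashrightarrow X_0$ is generically finite.
\item There is a Zariski dense set of smooth hyperplane sections of $\Pi_0$, each
of which is the central member of a holomorphic family $j'_t$ of parametrized
hyperplane sections such that $g\circ j'$ has good reduction in $U$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that all maps in $U$ are generically injective. By resolution of
indeterminacy and semistable reduction, $\Pi$ is birational to the generic fiber
of a projective family $\sP\to\Delta$, with $\sP$ smooth and $\sP_0$ reduced, on
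which $g$ becomes a holomorphic map $G\colon\sP\to\sX$. Let $F$ be a component of
$\sP_0$, and fix a non-zero linear form $x_0$ on $\bP^{e+1}_\bK$. The linear forms
$x$ with $\ord_F(x/x_0)\ge0$ make up a lattice. As $\ord_Ft=1$, a basis of this
lattice defines a meromorphic map $\psi_F\colon\sP\dashrightarrow\bP^{e+1}$ such
that $\psi_F(F)$ lies in no hyperplane. If $\psi_F(F)$ is a surface, it has degree
at least $e$. It is then the whole limit $\Pi_0$ in these coordinates, with
multiplicity one, and $F\dashrightarrow\Pi_0$ is birational.

The compositions of $g$ with parametrized hyperplane sections form an algebraic
family of dimension $e+4$ over $\bK$. Its closure $M\subset\sH$ is analytic, and
$M\cap U$ has dimension $e+4$ because it contains $f$. By choosing an arc in $M$
we write a given $f'\in M\cap U$ as the good reduction of some $g\circ j'$. Lift
$j'$ to a meromorphic map $\bP^1\times\Delta\dashrightarrow\sP$ and restrict it to
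$t=0$. This gives the normalization $\bP^1\to C$ of a curve $C$ in some component
$F$, and $f'$ is its composition with $G$. Unless $C$ is one of finitely many
curves along which $\psi_F$ is undefined, $\psi_F(C)$ lies in the limit of the
hyperplane containing the image of $j'$.

Curves $C$ which belong to finitely many families of dimension at most $e$ account
for a set of maps $f'$ of dimension at most $e+3$. If $\psi_F(F)$ is a curve, then
$C$ is a component of a fiber of $\psi_F|_F$, and such curves form families of
dimension $1\le e$. Hence there is an $F$ such that $\psi_F(F)$ is a surface and
the curves $\psi_F(C)$ include a Zariski dense set of smooth hyperplane sections.
For these, the limit of $j'_t$ has the full degree $e$, so $j'$ is holomorphic at
$t=0$. We may also discard all $F$ with $\dim G(F)\le1$, as they account for a set
of maps $f'$ of dimension at most $3$. The lemma follows.
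\end{proof}

\section{Ruled surfaces and the second Chern character}\label{sec:ruled}

For $u,v\in\bR^n$ we put
\[
  d(u)=\frac1\iota\sum_iu_i,\qquad q(u,v)=\sum_iu_iv_i-\lambda\,d(u)d(v),\qquad
  q(u)=q(u,u).
\]
A curve of type $a$ has degree $d(a)$. The number $\mu:=\iota^2/n-\lambda$ is
positive in every row of the table. So, by the Cauchy--Schwarz inequality, $q$ is
positive definite and
\begin{equation}\label{eq:cs}
  q(u)\ge\mu\,d(u)^2 .
\end{equation}

Let $\Sigma_0\to B$ be a $\bP^1$-bundle over a smooth projective curve, and let
$g\colon\Sigma_0\dashrightarrow X_0$ be a meromorphic map whose restriction to a
general fiber $\phi$ has type $a$. A splitting of $g^*T_{X_0}$ on the generic
fiber gives a rational section of the flag bundle. Hence there is a sequence of
point blow-ups $\pi\colon\Sigma\to\Sigma_0$ such that $g$ is holomorphic on
$\Sigma$ and there is a filtration by subbundles
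\[
  0=E_0\subset E_1\subset\dots\subset E_n=g^*T_{X_0},\qquad
  M_i:=E_i/E_{i-1},\qquad M_i\cdot\phi=a_i .
\]
For a divisor $D$ on $\Sigma$ we set $m(D)=(M_1\cdot D,\dots,M_n\cdot D)$, so that
$d(m(D))=g^*L\cdot D$. We denote by $e_\nu$ the total transform of the exceptional
curve of the $\nu$-th blow-up, and write $m_\nu=m(e_\nu)$.

\begin{lem}\label{lem:ruled}
In this situation the following holds.
\begin{enumerate}[(i)]
\item\label{it:two} If a smooth rational curve $C\subset\Sigma$ is not contracted
by $g$, then some entry of $m(C)$ is at least $2$.
\item\label{it:maj} If $C\cong\bP^1$ and $g|_C$ has type $b$, then
$q(a,m(C))\le q(a,b)$. If $C$ is any curve contracted by $g$, then
$q(a,m(C))\le0$.
\item\label{it:id} For every section $s$ of $\Sigma_0$ we have
\[
  \sum_\nu q(m_\nu)=2q\bigl(a,m(\pi^*s)\bigr)-s^2\,q(a).
\]
\end{enumerate}
\end{lem}

\begin{proof}
For (\ref{it:two}), the differential of $g$ maps $T_C=\sO(2)$ non-trivially to
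some $M_i|_C$. For (\ref{it:maj}), we sum by parts:
\begin{equation}\label{eq:abel}
  \sum_ia_i\,M_i\cdot C=\sum_{i<n}(a_i-a_{i+1})\deg E_i|_C+a_n\deg E_n|_C .
\end{equation}
Now $\deg E_i|_C\le b_1+\dots+b_i$, with equality for $i=n$. For a contracted
curve the same holds with $b=0$. For (\ref{it:id}), note that every divisor class
$D$ on $\Sigma$ satisfies
\[
  D^2=2(D\cdot\phi)(D\cdot\pi^*s)-s^2(D\cdot\phi)^2-\sum_\nu(D\cdot e_\nu)^2 .
\]
We substitute this into the equation $\sum_iM_i^2=\lambda(g^*L)^2$ given by
\eqref{eq:chern}.
\end{proof}

We call a free curve of degree one on $X_0$ a \emph{line}.

\begin{prop}\label{prop:line}
The manifold $X_0$ contains a line.
\end{prop}

\begin{proof}
Choose a free curve $f$ on $X_0$ whose type $b$ minimizes the positive integer
$q(b)$. By minimality $f$ is generically injective. Small deformations of $f$ are
free and at least as balanced, so they have type $b$ too. We may thus assume that
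$f$ passes through a very general point. Suppose that $d:=d(b)\ge2$.

Lift $f$ to $\tilde f\colon\bP^1_\bK\to S_\bK$. The space $S$ is an equivariant
compactification of the vector group $\bC^n$, with a reduced member of $|L|$ as
its boundary. After a general automorphism of $S$, the map $\tilde f$ is therefore
a $\bK^n$-valued rational function with $d$ distinct poles. By partial fractions
$\tilde f=f_1+f_2$, where $f_1$ and $f_2$ are non-constant and have no common
pole. Define
\[
  g\colon\bP^1_\bK\times\bP^1_\bK\dashrightarrow S_\bK,\qquad
  g(u,v)=f_1(u)+f_2(v).
\]
Near any point of the diagonal one summand is finite and acts on the other by
translation. So $g$ is regular along the diagonal, where it equals $\tilde f$.
Consequently the degrees of $g$ on the two rulings, which are positive, add up to
$d$. A ruling thus cannot dominate the image of $\tilde f$, and $g$ is generically
finite.

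We apply Lemma~\ref{lem:limit} with $e=2$. The minimal resolution $\Sigma_0$ of
$\Pi_0$ is $\bF_0$ or $\bF_2$, and we use the notation above for
$g_0\colon\Sigma_0\dashrightarrow X_0$. Its general fiber is free. Indeed, the
maps $f'$ in the proof of Lemma~\ref{lem:limit} which lie on a surface $G(F)$ not
containing $f(\bP^1)$ are excluded by shrinking $U$, so we may assume that the
image of $g_0$ contains a very general point. Hence $q(a)\ge q(b)$. Let $s$ be a
hyperplane section of type $b$ which avoids the centers of $\pi$. Then $s^2=2$,
and Lemma~\ref{lem:ruled} gives
\[
  0\le\sum_\nu q(m_\nu)=2q(a,m(s))-2q(a)\le2q(a,b)-2q(a)\le-q(a-b).
\]
So $a=b$, all $m_\nu$ vanish, and $q(a,m(s))=q(a,b)$.

It remains to exclude this case of equality. Let $G_l$ be the subquotient of the
filtration formed by the $M_i$ with $a_i=l$, and put $N=\sO(\pi^*(s-\phi))$. Since
the $m_\nu$ vanish, $G_l\otimes N^{-l}$ is an iterated extension of line bundles
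pulled back from $B=\bP^1$, and so is itself a pullback. By \eqref{eq:abel}, the
$G_l|_s$ are the Harder--Narasimhan quotients of $g_0^*T_{X_0}|_s$. Thus
$G_l\otimes N^{-l}$ is trivial on $s$, hence trivial. We conclude that
$g_0^*T_{X_0}$ is an iterated extension of non-negative powers of $N$.

If $\Sigma_0=\bF_0$, then $N$ has degree $0$ on the second ruling. The
differential of $g_0$ vanishes along this ruling, although $g_0$ is generically
finite. If $\Sigma_0=\bF_2$, then $N$ has degree $-1$ on the strict transform of
the negative section. This curve is contracted for the same reason, although it
has degree $-d$. Both cases are absurd, so $d=1$.
\end{proof}

\section{Products of projective lines}\label{sec:prod}

For $S=(\bP^1)^n$ we will show that the lines on $X_0$ cannot degenerate at all.
The tool is the following observation.

\begin{lem}\label{lem:field}
Let $\Sigma\to B$ be a fibration of a smooth projective surface with general fiber
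$\phi\cong\bP^1$. Let $A$ be a line bundle with $A\cdot\phi=2$ and $A^2\ge0$, and
let $A\to T_\Sigma$ be a non-zero map which is tangent to the fibers. Then
$\Sigma$ is a $\bP^1$-bundle over $B$, and $A$ maps isomorphically onto
$T_{\Sigma/B}$.
\end{lem}

\begin{proof}
Let $\pi\colon\Sigma\to\Sigma_0$ be a contraction to a $\bP^1$-bundle and put
$A_0=(\pi_*A)^{**}$. The induced map $A_0\to T_{\Sigma_0/B}$ vanishes on a sum of
$l\ge0$ fibers, so $A_0^2=-4l$. Writing $A=\pi^*A_0+V$ with $V$ exceptional, we
get $0\le A^2=-4l+V^2$. Hence $l=0$ and $V=0$. So near every point of $\Sigma_0$
there is a nowhere vanishing vector field which lifts to $\Sigma$. This is
impossible at a point which is blown up, and $\pi$ is an isomorphism.
\end{proof}

\begin{thm}\label{thm:prod}
Let $p\colon\sX\to\Delta$ be a proper holomorphic submersion with
$X_t\cong(\bP^1)^n$ for $t\ne0$. Then $p$ factors as
\[
  \sX=\sX^n\longrightarrow\sX^{n-1}\longrightarrow\dots\longrightarrow\sX^0=\Delta,
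  \qquad \sX^{i+1}=\bP(\sE_i),
\]
where $\sE_i$ is a rank-$2$ vector bundle on $\sX^i$ which is trivial on the
fibers over $t\ne0$. In particular, $X_0$ is an iterated $\bP^1$-bundle and is
projective.
\end{thm}

\begin{proof}
Let $f$ be a line on $X_0$. It has type $(2,0,\dots,0)$ and deforms to a fiber of
one of the projections $X_t\to(\bP^1)^{n-1}$. Let $H$ be the line bundle on $\sX$
which restricts to the pullback of $\sO(1)$ from the remaining factor. Then
$c_1(H)^2=0$. The sheaf $p_*(T_{\sX/\Delta}\otimes H^{-2})$ is free of rank one.
A generator is a map
\[
  \theta\colon H^{\otimes2}\longrightarrow T_{\sX/\Delta}
\]
which does not vanish identically on any fiber. For $t\ne0$ its image is the
relative tangent bundle of the projection. By continuity $\theta$ is tangent to
all deformations of $f$ in $X_0$.

Let $x\in X_0$ be arbitrary. The compactified family of deformations of $f$ covers
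$X_0$. In its parameter space we choose a curve, with normalization $B$, which
joins a member through $x$ to a general member. Let $\Sigma$ be the minimal
resolution of the normalization of the corresponding surface in $B\times X_0$, and
let $g\colon\Sigma\to X_0$ be the projection. Vector fields tangent to a surface
lift to its normalization \cite{Sei66}, and from there to the minimal resolution
\cite[Prop.~1.2]{BW74}. So $\theta$ induces a non-zero map
$g^*H^{\otimes2}\to T_\Sigma$ tangent to the fibers. As $(g^*H)^2=0$,
Lemma~\ref{lem:field} shows that $\Sigma$ is a $\bP^1$-bundle and that
$g^*H^{\otimes2}=T_{\Sigma/B}$.

Thus $g$ contracts no fiber, and $g^*\theta$, which is the differential
$T_{\Sigma/B}\to g^*T_{X_0}$, has at most isolated zeros. We apply
Lemma~\ref{lem:ruled} with this $\bP^1$-bundle as $\Sigma_0$. Here
$M_1=\pi^*T_{\Sigma/B}+V$, where $V$ is the exceptional divisor on which the
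pulled back differential vanishes. For any section $s$ we have
$M_1\cdot\pi^*s=s^2$. Since $a=(2,0,\dots,0)$ and $\lambda=0$, we obtain
\[
  \sum_\nu q(m_\nu)=4s^2-4s^2=0 .
\]
Hence $V=0$, and $g^*\theta$ has no zeros.

It follows that $\theta$ vanishes nowhere on $\sX$ and defines a regular foliation
whose leaves are all isomorphic to $\bP^1$. By Reeb stability its leaves are the
fibers of a $\bP^1$-bundle $\sX\to\sX^{n-1}$ over a complex manifold. This bundle
is $\bP(\sE_{n-1})$, where $\sE_{n-1}$ is dual to the direct image of $H$. The map
$\sX^{n-1}\to\Delta$ is a proper submersion whose fibers over $t\ne0$ are
$(\bP^1)^{n-1}$, and $\sE_{n-1}$ is trivial on them. We conclude by induction on
$n$.
\end{proof}

\begin{rem}
Conversely, every such tower has fibers $(\bP^1)^n$ over $t\ne0$. The bundles need
not split over $t=0$, as a construction of Str{\o}mme \cite{Str83} shows. On
$\bP^1\times\bP^1$ let $A=\sO(1,1)$, and take $u,v\in H^0(A)$ and
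$w\in H^0(A^{\otimes2})$ without common zeros. The cohomology of the monad
\[
  A^{-1}\xrightarrow{\,(w,u,v,t)\,}A\oplus\sO\oplus\sO\oplus A^{-1}
  \xrightarrow{\,(-t,-v,u,w)\,}A
\]
is trivial for $t\ne0$. For $t=0$ it contains $A$ and has $c_1=c_2=0$, so it is
not a sum of line bundles.
\end{rem}

\section{Irreducible spaces}\label{sec:irr}

In this section $S$ is one of the irreducible spaces in the table. One checks that
\begin{equation}\label{eq:num}
  \iota\ge2\lambda\qquad\text{and}\qquad 2\mu\ge\lambda>0 .
\end{equation}
We begin with a version of bend-and-break which needs no hypothesis on $X_0$.

\begin{prop}\label{prop:standard}
A general member of any component of the space of lines on $X_0$ is standard.
\end{prop}

\begin{proof}
Let $f$ be general, of type $a$, and put $r=a_1\ge2$. If $f$ is not standard, then
$r\ge3$ or $a_1=a_2=2$. Fix distinct points $u_1,\dots,u_r\in\bP^1$. Evaluation at
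these points has constant rank near $f$, and the kernel of its differential is
$H^0(f^*T_{X_0}(-r))$. So its fiber through $f$ contains maps which are not
reparametrizations of $f$. This gives a generically finite meromorphic map
$g\colon\Sigma_0=\bP^1\times B\dashrightarrow X_0$ which contracts the sections
$\{u_j\}\times B$ and has type $a$ on the general fiber.

Let $I$ be the set of those $\nu$ whose center lies on the strict transform of one
of these sections. We average Lemma~\ref{lem:ruled}(\ref{it:id}) over the $r$
sections and apply (\ref{it:maj}) to their strict transforms. This yields
\begin{equation}\label{eq:cost}
  \sum_{\nu\notin I}q(m_\nu)+\sum_{\nu\in I}c(m_\nu)\le0,\qquad
  c(m):=q(m)-\tfrac2r\,q(a,m).
\end{equation}

We claim that $c(m)\ge0$ whenever $m\in\bZ^n$ and $\delta:=d(m)\in\bZ$. Put
$w=a/r\in[0,1]^n$ and $y=|\delta-1/r|\ge1/r$, so that
\[
  c(m)=\sum_im_i(m_i-2w_i)-\lambda\bigl(y^2-\tfrac1{r^2}\bigr)=q(m-w)-q(w).
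\]
Suppose first that $\lambda(y+1/r)\ge\iota$. Then $y>1$ by \eqref{eq:num}, and
\[
  q(w)\le\frac\iota r-\frac\lambda{r^2}\le\frac{\lambda y}r\le\mu y<\mu y^2
  \le q(m-w)
\]
by \eqref{eq:cs}. So $c(m)>0$. In the remaining case we sum the inequalities
$m_i(m_i+1-2w_i)\ge0$ if $\delta\le0$, and $(m_i-1)(m_i-2w_i)\ge0$ if
$\delta\ge1$. Both hold because $m_i$ is an integer, and either way we get
\[
  c(m)\ge\bigl(y-\tfrac1r\bigr)\bigl(\iota-\lambda(y+\tfrac1r)\bigr)\ge0 .
\]
This proves the claim. It also shows that $c(m)=0$ implies
\begin{equation}\label{eq:equality}
  \delta\in\{0,2/r\}\qquad\text{and}\qquad
  m_i-\delta\in\{0,\,2w_i-1\}\quad\text{for all }i.
\end{equation}

By \eqref{eq:cost}, we have $m_\nu=0$ for $\nu\notin I$, and $m_\nu$ satisfies
\eqref{eq:equality} for $\nu\in I$. So for each $\pi$-exceptional curve $C$, the
vector $m(C)$ is a difference of two vectors satisfying \eqref{eq:equality}, and
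its entries are at most $g^*L\cdot C+1$. By Lemma~\ref{lem:ruled}(\ref{it:two}),
$C$ is contracted unless $r=2$ and $g^*L\cdot C=1$. If $r=2$, the same applies to
the strict transform of a fiber, because \eqref{eq:equality} is then preserved by
$m\mapsto a-m$.

In all cases, every fiber of $\Sigma\to B$ has exactly one component which is not
contracted, and this component has multiplicity one. Blowing down the others, we
obtain a $\bP^1$-bundle on which $g$ is holomorphic and contracts two different
sections. Both have negative self-intersection, which is impossible.
\end{proof}

The next proposition is the only place where the additional hypothesis on $X_0$
enters.

\begin{prop}\label{prop:plane}
Assume that no rational curve in $X_0$ is homologous to zero. Let
$\Pi\subset S_\bK$ be a plane containing a line whose good reduction exists and is
standard. Then the inclusion of $\Pi$ extends, in suitable coordinates, to a
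holomorphic map $\bP^2\times\Delta\to\sX$.
\end{prop}

\begin{proof}
Lemma~\ref{lem:limit} gives a meromorphic map
$G\colon\bP^2\times\Delta\dashrightarrow\sX$ whose restriction $g_0$ to $t=0$ is
generically finite and maps a general line to a standard line. We first show that
$g_0$ is holomorphic.

Let $\Sigma_0$ be the blow-up of $\bP^2$ at a general point, with exceptional
section $s$. Near $s$ we have $E_1=T_{\Sigma_0/B}$, so $E_1$ has degree $-1$ on
$\pi^*s$. As $\pi^*s$ is contracted and $a_1-a_2=1$, formula \eqref{eq:abel} gives
$q(a,m(\pi^*s))\le-1$. Since $q(a)=\iota+2-\lambda$, we obtain
\begin{equation}\label{eq:budget}
  \sum_\nu q(m_\nu)\le\iota-\lambda .
\end{equation}
On the other hand, let $m\in\bZ^n$ be such that $\delta=|d(m)|$ is a positive
integer. If $\lambda(\delta+1)\le\iota$, then
\[
  q(m)\ge\iota\delta-\lambda\delta^2
  =\iota-\lambda+(\delta-1)\bigl(\iota-\lambda(\delta+1)\bigr)\ge\iota-\lambda ,
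\]
and the first inequality is strict if some $m_i\ge2$. If
$\lambda(\delta+1)>\iota$, then $\delta\ge2$ and
$q(m)\ge\mu\delta^2\ge\lambda\delta>\iota-\lambda$, by \eqref{eq:cs} and
\eqref{eq:num}.

Suppose that $g_0$ is not holomorphic. Then some $\pi$-exceptional curve is not
contracted, and by hypothesis its degree is non-zero. Hence $d(m_\nu)\ne0$ for
some $\nu$, and by \eqref{eq:budget} all other $m_{\nu'}$ vanish. The curve $C$
created by the $\nu$-th blow-up thus has $m(C)=m_\nu$. It has non-zero degree, so
it is not contracted, and some entry of $m_\nu$ is at least $2$. This contradicts
\eqref{eq:budget}.

Now let $T\subset\bP^2\times\Delta$ be the surface swept out by a family $j'$ as
in Lemma~\ref{lem:limit}(ii), with $j'_0$ general. Its preimage in the graph of
$G$ has pure dimension two and has no component over $t=0$. So it is the graph of
the holomorphic map $G|_T$, and $G$ is holomorphic along $T$. Therefore $G$ has
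only finitely many points of indeterminacy. A small closed ball in $\bP^2$ around
such a point is mapped by $g_0$ into a coordinate chart of $\sX$. For small $t$
its boundary sphere is mapped into the same chart, and $G$ extends holomorphically
by Hartogs' theorem.
\end{proof}

We recall what we need from Hwang and Mok \cite{HM98}. Let $Y$ be an irreducible
Hermitian symmetric space of compact type and rank at least two, and let
$Y'\subset\bP(V)$ be its variety of line directions. By a \emph{$Y$-structure} on
a manifold we mean a holomorphic field of subvarieties of the projectivized
tangent spaces, each projectively equivalent to $Y'$.
\begin{enumerate}[(a)]
\item Every K\"ahler global deformation of $Y$ is isomorphic to $Y$
\cite[Thm.~1]{HM98}.
\item The tangent lines of $Y'$ span $\bigwedge^2V$ \cite[\S5]{HM98}.
\item Let $Y_0$ be a global deformation of $Y$. If the $Y$-structures of the
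nearby fibers extend holomorphically to $Y_0$ outside a proper analytic subset,
then $Y_0\cong Y$ \cite[Props.~1--3]{HM98}.
\end{enumerate}
We also use that a $Y$-structure determines a normal Cartan connection, depending
holomorphically on parameters, whose vanishing curvature characterizes the
structures which are locally isomorphic to that of $Y$ \cite{Och70}.

\begin{thm}\label{thm:irr}
Let $S$ be $\Gr(k,2k)$ with $k\ge3$, a spinor variety $\bS_k$ with $k\ge5$, the
Cayley plane $E_6/P_1$ or the Freudenthal variety $E_7/P_7$. Let $X_0$ be a global
deformation of $S$ in which no rational curve is homologous to zero. Then
$X_0\cong S$.
\end{thm}

\begin{proof}
Let $\sigma$ be a section of $p$ through a very general point $x\in X_0$. Consider
the maps $f\colon\bP^1\to X_t$ of degree one with $f(0)=\sigma(t)$. They are free,
and $\Aut(\bP^1,0)$ acts freely and properly on them. The quotient is a manifold
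$\sZ$ with a submersion to $\Delta$, and $\sZ_t\cong Z$ for $t\ne0$. By
Propositions~\ref{prop:line} and~\ref{prop:standard}, $\sZ_0$ is non-empty and the
standard lines are dense in it. We do not know yet that $\sZ_0$ is compact. The
tangent map
\[
  \tau\colon\sZ_t\dashrightarrow\bP(T_{\sigma(t)}X_t)
\]
is an immersion at every standard line.

\emph{Step 1: Pencils.} A line in $Z_\bK$ is the pencil of lines through $\sigma$
in a plane of $S_\bK$. If it contains a section of $\sZ$ through a standard point
of $\sZ_0$, then by Proposition~\ref{prop:plane} it extends to a holomorphic map
$\bP^1\times\Delta\to\sZ$ which is non-constant at $t=0$. Since $Z$ has rank two,
any two points of $Z_\bK$ are joined by a chain of two lines. So any two standard
points of $\sZ_0$ are joined by a connected curve, and $\sZ_0$ is connected.

\emph{Step 2: The directions of pencils.} Let $\zeta$ be a section of $\sZ$
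through a very general point $z\in\sZ_0$. For $t\ne0$ let
$W_t\subset\bP(T_{\zeta(t)}\sZ_t)$ be the variety of directions of pencils, and
let $\sW\to\Delta$ be the closure of this family. We claim that $\sW$ is smooth
over $\Delta$.

An arc in $\sW$ through a point $\omega\in W_0$, not contained in $W_0$, is a
pencil over $\bK$. By Step~1 it converges to a non-constant map
$h\colon\bP^1\to\sZ_0$ with $h(0)=z$. The map $\tau\circ h$ is the projectivized
differential of a map $\bP^2\to X_0$ at a point. It is non-constant, because
$\tau$ is an immersion at $z$. So $\tau$ is holomorphic along $h$, and
$\tau\circ h$ is an isomorphism onto a line. In particular $h$ is determined by
$\omega$ up to reparametrization. The bundle $h^*T_{\sZ_0}$ is nef, as $z$ is very
general, and it is a subsheaf of $\sO(2)\oplus\sO(1)^{\oplus(n-2)}$. Hence $h$ is
a standard curve in $\sZ_0$. Its deformations through $\zeta$ therefore form a
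germ which is smooth over $\Delta$ and is embedded into $\sW$ by taking tangent
directions. Every arc through $\omega$ as above lies in this germ, which proves
the claim.

It follows that $W_0$ is projectively equivalent to $W$. For $S=\Gr(k,2k)$, it
consists of two disjoint linear spaces. In the other cases $(W_0,\sO(1))$ is
isomorphic to $(W,\sO(1))$. For $W=\Gr(2,5)$ and $W=\bS_5$ this is (a). For
$W=\bP^1\times\bP^{k-3}$, semicontinuity shows that the complete linear system
embeds $W_0$ as a smooth variety of minimal degree, and since its degree equals
its dimension it is again the Segre variety. Thus $W_0$ is an isomorphic linear
projection of $W$. The secant variety of $W$ is the whole ambient space in all
three cases, so the projection is trivial.

\emph{Step 3: The directions of lines.} The varieties of directions of pencils
depend meromorphically on the point of $\sZ$. By Step~2 they form, near $z$, a
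holomorphic family of varieties projectively equivalent to $W$. We deduce that
there are an open set $V\subset Z$ and a holomorphic family of open embeddings
$\varphi_t\colon V\to\sZ_t$ which for $t\ne0$ are restrictions of isomorphisms
$Z\to\sZ_t$. If $Z$ is irreducible, we have a family of $Z$-structures. Their
Cartan connections are flat for $t\ne0$, hence also for $t=0$, and we invert the
developing maps. If $Z=\bP^{k-1}\times\bP^{k-1}$, we have two complementary
foliations whose leaves are mapped by $\tau$ to open subsets of linear spaces. We
then identify a neighborhood of $\zeta(t)$ with the product of the two leaves
through this point.

For $t\ne0$ the map $\tau\circ\varphi_t$ is induced by a linear isomorphism
$A_t\colon\bC^n\to T_{\sigma(t)}X_t$. We normalize $A_t$ to have norm one and let
$A_0\ne0$ be a limit of these maps. Then $\tau\circ\varphi_0$ is induced by $A_0$.
As $\sZ_0$ is connected, the linear span $D_x\subset T_xX_0$ of the tangent
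directions of all lines through $x$ is the image of $A_0$.

\emph{Step 4: Conclusion.} We now argue as in \cite[\S\S4--5]{HM98}. The spaces
$D_x$ define a saturated subsheaf $D\subset T_{X_0}$. Along a general line, $D$
contains the positive part of $T_{X_0}$. So the surfaces swept out by
one-parameter families of standard lines through a point are tangent to $D$. Hence
the Frobenius bracket $\bigwedge^2D_x\to T_xX_0/D_x$ vanishes on the tangent lines
of $\tau(\sZ_0)$. By (b) and Step~3 these span $\bigwedge^2D_x$, and $D$ is
integrable.

A general line avoids the singular locus of this foliation and lies in a leaf. By
the Bott connection, $\det(T_{X_0}/D)$ has degree zero on it, so this line bundle
is trivial. If $D\ne T_{X_0}$, we obtain a non-zero holomorphic form of positive
degree, contrary to Lemma~\ref{lem:bimero}. Thus $A_0$ is invertible, and the
varieties $\tau(\sZ_t)$ converge to a variety projectively equivalent to $Z$.

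The $S$-structures of the fibers $X_t$, $t\ne0$, depend meromorphically on the
point of $\sX$ by Lemma~\ref{lem:bimero}. We have shown that they extend at a very
general point of $X_0$, hence outside a proper analytic subset. Now (c) gives
$X_0\cong S$.
\end{proof}

\begin{rem}
We do not know whether a global deformation of one of these spaces can contain a
rational curve homologous to zero. Such a curve may contribute much less than
$\iota-\lambda$ to the sum in \eqref{eq:budget}, so our estimate does not exclude
it. For $\Gr(k,N)$ with $2\le k<N/2$ the class $\ch_2$ is not a multiple of $L^2$,
and already Proposition~\ref{prop:line} would need a different proof. Lagrangian
Grassmannians contain no planes, so Step~1 does not apply to them.
\end{rem}

\begin{thebibliography}{Hwa95}

\bibitem[AC12]{AC12}
C.~Araujo and A.-M.~Castravet, \emph{Polarized minimal families of rational curves
and higher Fano manifolds}, Amer. J. Math. \textbf{134} (2012), 87--107.

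\bibitem[Bri65]{Bri65}
E.~Brieskorn, \emph{\"Uber holomorphe $P_n$-B\"undel \"uber $P_1$}, Math. Ann.
\textbf{157} (1965), 343--357.

\bibitem[BW74]{BW74}
D.~Burns and J.~Wahl, \emph{Local contributions to global deformations of
surfaces}, Invent. Math. \textbf{26} (1974), 67--88.

\bibitem[dJS07]{dJS07}
A.~J.~de Jong and J.~Starr, \emph{Higher Fano manifolds and rational surfaces},
Duke Math. J. \textbf{139} (2007), 173--183.

\bibitem[Fuj82]{Fuj82}
A.~Fujiki, \emph{On the Douady space of a compact complex space in the category
$\mathcal C$}, Nagoya Math. J. \textbf{85} (1982), 189--211.

\bibitem[HM98]{HM98}
J.-M.~Hwang and N.~Mok, \emph{Rigidity of irreducible Hermitian symmetric spaces
of the compact type under K\"ahler deformation}, Invent. Math. \textbf{131}
(1998), 393--418.

\bibitem[Hwa95]{Hwa95}
J.-M.~Hwang, \emph{Nondeformability of the complex hyperquadric}, Invent. Math.
\textbf{120} (1995), 317--338.

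\bibitem[Kol91]{Kol91}
J.~Koll\'ar, \emph{Flips, flops, minimal models, etc.}, Surveys in Differential
Geometry \textbf{1} (1991), 113--199.

\bibitem[Kol96]{Kol96}
J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, Berlin, 1996.

\bibitem[KS58]{KS58}
K.~Kodaira and D.~C.~Spencer, \emph{On deformations of complex analytic
structures. I, II}, Ann. of Math. (2) \textbf{67} (1958), 328--466.

\bibitem[Li18]{Li18}
Q.~Li, \emph{Deformation of product of complex Fano manifolds}, arXiv:1803.03883.

\bibitem[Mor79]{Mor79}
S.~Mori, \emph{Projective manifolds with ample tangent bundles}, Ann. of Math. (2)
\textbf{110} (1979), 593--606.

\bibitem[Nak98]{Nak98}
I.~Nakamura, \emph{Global deformations of $\mathbf P^2$-bundles over
$\mathbf P^1$}, J. Math. Kyoto Univ. \textbf{38} (1998), 29--54.

\bibitem[Och70]{Och70}
T.~Ochiai, \emph{Geometry associated with semisimple flat homogeneous spaces},
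Trans. Amer. Math. Soc. \textbf{152} (1970), 159--193.

\bibitem[Sei66]{Sei66}
A.~Seidenberg, \emph{Derivations and integral closure}, Pacific J. Math.
\textbf{16} (1966), 167--173.

\bibitem[Siu89]{Siu89}
Y.-T.~Siu, \emph{Nondeformability of the complex projective space}, J. Reine
Angew. Math. \textbf{399} (1989), 208--219; errata, ibid. \textbf{431} (1992),
65--74.

\bibitem[Str83]{Str83}
S.~A.~Str{\o}mme, \emph{Deforming vector bundles on the projective plane}, Math.
Ann. \textbf{263} (1983), 385--397.

\end{thebibliography}
\end{document}
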